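\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand\ric{\operatorname{Ric}}
\newcommand\tr{\operatorname{tr}}
\newcommand\dv{\operatorname{div}}
\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\MM{\mathcal{M}}
\newcommand\BB{\mathcal{B}}
\newcommand\DD{\mathcal{D}}
\newcommand\GG{\mathcal{G}}
\newcommand\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title[Black rings with a cosmological constant]{Gluing construction of black rings with a cosmological constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that vacuum black rings exist in anti-de Sitter space and in de Sitter space, in every spacetime dimension $D\geq 5$. They are obtained by gluing a thin boosted black string along a circle. The construction also gives black tori, and any number of concentric horizons. In de Sitter space it gives a static solution with a single black hole whose horizon is $S^1\times S^{D-3}$.
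\end{abstract}
\maketitle

\section{Introduction}\label{intro}
In general relativity, a black hole in equilibrium is described by a stationary solution of the Einstein equations. In vacuum, with a nonzero cosmological constant and a suitable unit of length, these are
\begin{equation}\label{ein}
\ric_g=(D-1)\lambda g,\qquad \lambda=\pm1,
\end{equation}
where $g$ is a Lorentzian metric in dimension $D$. The basic solution is
\begin{equation}\label{back}
g_\lambda=-f\,dt^2+f^{-1}dR^2+R^2g_{S^{D-2}},\qquad f=1-\lambda R^2,
\end{equation}
on $\RR\times B$, where $R=|X|$ and $B=\{X\in\RR^{D-1}:f>0\}$. This is anti-de Sitter space if $\lambda=-1$, and the static patch of de Sitter space if $\lambda=1$. The explicit rotating black holes in these backgrounds \cite{GLPP05} have spherical horizons.

When the cosmological constant is zero, Emparan and Reall \cite{ER02} found a five-dimensional black hole with horizon $S^1\times S^2$, called a black ring. This raised the question whether black rings exist when the cosmological constant is not zero; see \cite{ER08, KW17}. Caldarelli, Emparan and Rodr\'iguez \cite{CER08} constructed approximate thin rings for both signs of $\lambda$, following the matched asymptotic expansions of \cite{EHNOR07}, and predicted a static ring in de Sitter space. Armas and Obers \cite{AO11} extended these predictions to other topologies by the blackfold approximation of \cite{EHNO10}. Figueras and Tunyasuvunakool \cite{FT15} found five-dimensional anti-de Sitter rings numerically. In the opposite direction, Khuri and Woolgar \cite{KW17} showed that de Sitter rings with a degenerate horizon do not exist. To our knowledge, there has been no exact solution and no existence proof, for either sign of $\lambda$, in any dimension.

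Gluing is a natural way to approach such a problem. Lin \cite{Lin13} constructed metrics of constant $Q$-curvature by shrinking an asymptotically flat manifold of zero $Q$-curvature and inserting it into a nondegenerate manifold of constant $Q$-curvature. There the linearized operator is inverted on each piece, with a weight lying between two indicial roots, and the inverses are joined by logarithmic cut-off functions as in \cite{DK90}. For equation \eqref{ein} with $\lambda=1$, McCormick \cite{McC26} and LeFloch and Rozoy \cite{LR26} recently obtained static solutions with several black holes, by inserting small black holes at isolated points.

In this paper we adapt the scheme of \cite{Lin13} to insert a thin Ricci-flat black string into $g_\lambda$ along a circle. Tori can be treated at the same time, so we fix an integer $p$ with
\[
1\leq p\leq\min\{D-4,\ (D-1)/2\}.
\]
Black rings are the case $p=1$. Write $\RR^{D-1}=\CC^p\times\RR^q$, with coordinates $X_a=|X_a|e^{i\varphi_a}$ and $X'$. Set $Z=\sum_a\partial_{\varphi_a}$ and
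\[
\Gamma(R)=\{|X_1|=\dots=|X_p|=R/\sqrt p,\ X'=0\}.
\]
Given radii $R_1,\dots,R_N$, let
\[
\MM_\eps=\RR\times\{X\in B:\operatorname{dist}(X,\Gamma(R_i))>\eps\text{ for all }i\},
\]
where distance is measured in the spatial metric of $g_\lambda$. We prove the following two theorems.

\begin{theorem}\label{Thm1}
Let $D\geq5$, $\lambda=\pm1$ and $0<R_1<\dots<R_N$. If $\lambda=1$, assume $R_N^2<p/(D-2)$. For every sufficiently small $\eps>0$ there is a smooth Lorentzian solution $g$ of \eqref{ein} on $\MM_\eps$ with the following properties.

(i) It is invariant under $\RR\times T^p\times O(q)$. As $\eps\to0$ it tends to $g_\lambda$ in $C^2$ on compact sets away from the tori.

(ii) It extends as a solution across the $i$-th inner boundary, which becomes a bifurcate Killing horizon with cross-section $T^p\times S^{D-2-p}$. This horizon is generated by $\partial_t+\Omega_iZ$, where
\begin{equation}\label{omega}
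\lim_{\eps\to0}\Omega_i^2=\frac{1-\lambda R_i^2}{R_i^2}\cdot\frac{p-\lambda(D-2)R_i^2}{D-3-\lambda(D-2)R_i^2}.
\end{equation}

(iii) If $\lambda=-1$, then $g-g_\lambda=O(R^{2-D})$ in a static orthonormal frame, and $g$ has a $C^2$ conformal compactification with the standard boundary metric $-dt^2+g_{S^{D-2}}$. If $\lambda=1$, then $g$ extends as a solution across $R=1$, which becomes a bifurcate Killing horizon of $\partial_t$ with cross-section $S^{D-2}$.

(iv) The form $dt$ is timelike on $\MM_\eps$, and $\MM_\eps$ is the domain of outer communication. That is, in the extended spacetime $\MM_\eps=I^+(\mathcal O)\cap I^-(\mathcal O)$ for every orbit $\mathcal O$ of $\partial_t$ in $\MM_\eps$ at distance at least $\sqrt\eps$ from the tori.
\end{theorem}

\begin{theorem}\label{Thm2}
Let $D\geq5$, $\lambda=1$ and $N=1$. For every sufficiently small $\eps>0$ there are a radius $R_1=\sqrt{p/(D-2)}+o(1)$ and a static solution of \eqref{ein} on $\MM_\eps$ which satisfies (i)--(iv) with $\Omega_1=0$.
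\end{theorem}

The proofs need information about the linearized equation on the two pieces. On a Riemannian Einstein manifold, let $L=\nabla^*\nabla-2\mathring R$ act on symmetric $2$-tensors, where $\mathring R$ is the usual action of the curvature tensor, with $\mathring Rg=\ric$. Let $P=\nabla^*\nabla-\ric$ act on $1$-forms. Let $M$ be the complete Riemannian manifold obtained from \eqref{back} by replacing $-dt^2$ with $d\theta^2$, $\theta\in\RR/2\pi\mathbb Z$. It is the round $S^D$ if $\lambda=1$, and a hyperbolic $S^1\times\RR^{D-1}$ if $\lambda=-1$.

\begin{prop}\label{p1}
If $\lambda=1$, then $L:C^{2,\alpha}(M)\to C^{0,\alpha}(M)$ is invertible and the kernel of $P$ consists of Killing forms. If $\lambda=-1$, then $L$ and $P$ are invertible from $f^{(2-D)/2}C^{2,\alpha}(M)$ to $f^{(2-D)/2}C^{0,\alpha}(M)$.
\end{prop}

\begin{prop}\label{p2}
Let $\Sigma=\RR^2\times S^{m-1}$, $m\geq3$, be the Riemannian Schwarzschild manifold. Let $h$ be an $S^1$-invariant solution of $Lh=0$ on $\Sigma$ which decays like a negative power of the distance. Then $h$ is a linear combination of the Hessians of the harmonic functions $u_1,\dots,u_m$ asymptotic to the Euclidean coordinates.
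\end{prop}

Doubling a time slice of the static ring gives a Riemannian consequence.

\begin{cor}\label{Cor1}
For every $n\geq4$, the manifold $(S^1\times S^{n-1})\#(S^2\times S^{n-2})$ carries a metric $\gamma$ and a function $u$ with
\[
\nabla^2u=u(\ric_\gamma-n\gamma),\qquad \Delta u=-nu,
\]
such that $u^{-1}(0)$ is the disjoint union of $S^{n-1}$ and $S^1\times S^{n-2}$.
\end{cor}

\noindent\textbf{Remark 1.}
In contrast with \cite{Lin13}, the asymptotically flat piece here has a kernel. It leaves one scalar obstruction for each horizon, in the manner of \cite{Biq13, GV16}. We show that its leading term is a positive multiple of
\begin{equation}\label{F}
\mathcal F(R,\sigma)=(D-3-p)\sinh^2\sigma-p+\lambda(D-2)R^2,
\end{equation}
where $\sigma$ is the boost of the string. The condition $\mathcal F=0$ is the equilibrium condition found formally in \cite{CER08, AO11}. What is new is that it leads to exact solutions.

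\medskip
\noindent\textbf{Remark 2.}
Several tools come from elsewhere. We treat a rotating horizon as the origin of polar coordinates, as in \cite{AKW12}, and we use complex metrics obtained by Wick rotation, as in \cite{CDK18}. Proposition \ref{p1} is standard; for $\lambda=-1$ the argument is that of \cite{GL91}. Proposition \ref{p2} is a form of the perturbative uniqueness of Schwarzschild, studied by mode analysis in \cite{Kod04}. We prove the version we need using the cylindrical conformal metric of \cite{AM17}.

\medskip
Section \ref{pre} sets up the gauge and the regularity condition at a horizon, and Section \ref{app} defines the approximate metric. Section \ref{each} inverts the linearized operator on each piece, using Propositions \ref{p1} and \ref{p2}, which are proved in Sections \ref{ex1} and \ref{ex2}. In Section \ref{main} we join the inverses, solve the equation up to the obstruction, and then remove the obstruction.

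\section{Gluing Construction}\label{gluing}
Throughout, $m=D-1-p\geq3$ is the codimension of the tori in $B$, and $\alpha\in(0,1)$ is fixed. Let $\GG$ be the group generated by the translations of $t$, by $T^p$ and $O(q)$, by the permutations of $X_1,\dots,X_p$, and by
\[
\iota:(t,X_a,X')\mapsto(-t,\overline{X}_a,X').
\]
For Theorem \ref{Thm2} we add the reflection $t\mapsto-t$ to $\GG$ and take the boost to be zero. The word \emph{invariant}, without qualification, means $\GG$-invariant. We fix a smooth function $\zeta:\RR\to[0,1]$ with $\zeta=0$ on $(-\infty,2]$ and $\zeta=1$ on $[3,\infty)$.

\subsection{\bf Background material.}\label{pre}
For a metric $g$ of any signature, set
\[
E(g)=\ric_g-(D-1)\lambda g,\qquad \BB_gh=\dv_gh-\tfrac12d\tr_gh,\qquad (\DD_g\xi)_{ab}=\nabla_{(a}\xi_{b)},
\]
\[
L_gh=-\nabla^a\nabla_ah-2\mathring Rh+\ric\circ h+h\circ\ric-2(D-1)\lambda h,
\]
and $P_g\xi=-\nabla^a\nabla_a\xi-\ric(\xi)$. The standard identities are
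\begin{equation}\label{ids}
E'_g(h)=\tfrac12L_gh+\DD_g\BB_gh,\qquad \BB_gE(g)=0,\qquad \BB_g\DD_g=-\tfrac12P_g.
\end{equation}
On $M$, the operators $L_g$ and $P_g$ are $L$ and $P$. For a Ricci-flat metric we have similarly $\ric'(h)=\frac12Lh+\DD\BB h$.

Suppose the components of a tensor $w$ do not depend on a time coordinate $T$. Its \emph{Wick rotation} $w^\natural$ is the complex tensor obtained by substituting $dT=i\,d\theta$. This is a constant linear substitution in a variable on which nothing depends. Hence it commutes with contractions, covariant derivatives and curvature, and so with all the operators above. Complex conjugation of $w$ corresponds to conjugation of $w^\natural$ followed by $\theta\mapsto-\theta$. This operation preserves all the function spaces used below. Therefore, when a linear equation with real Lorentzian data has a unique solution after Wick rotation, that solution comes from a real tensor.

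\begin{lemma}\label{horizon}
Let $g$ be a Lorentzian solution of \eqref{ein} on $\RR_T\times\{0<V<V_0\}\times Y$. Assume that it is invariant under $\partial_T$ and under a cocompact group of analytic diffeomorphisms of $Y$. Let $\kappa>0$ and $z=Ve^{i\kappa\theta}$. Suppose $g^\natural$ extends across $z=0$ as a nondegenerate real-analytic tensor. Then, in the coordinates $z_\pm=Ve^{\pm\kappa T}$, the metric $g$ extends analytically to a solution on $\{|z_+z_-|<c\}\times Y$ for some $c>0$. The set $\{z_+z_-=0\}$ is a bifurcate Killing horizon of $\partial_T$.
\end{lemma}
\begin{proof}
Expand $g^\natural$ in $dz$, $d\bar z$ and forms on $Y$. By rotation invariance, the coefficient of a term containing $dz^jd\bar z^k$ is an analytic function of $z\bar z$ and of the point of $Y$, multiplied by $\bar z^{j-k}$ if $j\geq k$ and by $z^{k-j}$ otherwise. Replacing $(z,\bar z)$ by $(z_+,z_-)$ gives an analytic nondegenerate tensor for small $|z_+z_-|$. It equals $g$ where $z_\pm>0$. By analytic continuation it is real, Lorentzian and satisfies \eqref{ein}.

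On $z_-=0$ the components $g(\partial_+,\partial_+)$ and $g(\partial_+,TY)$ vanish. So this hypersurface is null with normal $\partial_+$. The same argument applies to $z_+=0$. Finally, $\partial_T=\kappa(z_+\partial_+-z_-\partial_-)$.
\end{proof}

With $T=t$, the Wick rotation of $g_\lambda$ is the metric of $M$. For $\lambda=1$ we have $M=\{|z|^2+|X|^2=1\}$, where $z=\sqrt f\,e^{i\theta}$.

The second model is the Schwarzschild manifold $\Sigma$. For $x\in\RR^m$ with $\rho=|x|\geq1$, put
\begin{equation}\label{schw}
U=\rho^{2-m},\qquad V=\frac{1-U}{1+U},\qquad g_\Sigma=V^2d\theta^2+(1+U)^{\frac4{m-2}}|dx|^2 .
\end{equation}
Let $\kappa=(m-2)2^{-m/(m-2)}$ and give $\theta$ the period $2\pi/\kappa$. Then $g_\Sigma$ is Ricci-flat. It is analytic across $\rho=1$ in the coordinates $z=Ve^{i\kappa\theta}$ and $x/\rho\in S^{m-1}$.

\subsection{\bf Approximate metric near the tori.}\label{app}
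To each radius $R_i$ we attach a boost $\sigma_i\in\RR$. The parameters $(R_i,\sigma_i)$ range over a compact set on which the radii are distinct and positive and $f(R_i)>0$. All constants will be uniform on this set and independent of $\eps$. We describe the construction near one torus $\Gamma(R_0)$, with boost $\sigma$.

The slice $\{t=0,\ \varphi_a=0\}$ is totally geodesic and has dimension $m$. Let $x$ be normal coordinates on it, centered at its intersection with the torus, with $\partial_{x_1}$ pointing in the direction of increasing $R$. Then $r=|x|$ is the distance to the torus. We fix a small $r_0>0$ such that the tubes $\{r\leq2r_0\}$ are embedded and disjoint. In the coordinates $(t,\varphi,x)$, the components of an invariant tensor depend only on $x$. The symbol $O(r^a)$ includes the bounds $O(r^{a-j})$ for the derivatives of order $j$, and likewise for $O(\rho^a)$.

Put $\hat t=\sqrt{f(R_0)}\,t$ and $s=\frac{R_0}p\sum\varphi_a$. Choose linear functions $y'=(y_2,\dots,y_p)$ of $\varphi$ such that $\frac{R_0^2}p\sum d\varphi_a^2=ds^2+|dy'|^2$. Then
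\begin{equation}\label{taylor}
g_\lambda=\eta_0+\eta_1+O(r^2),\qquad \eta_0=-d\hat t^{\,2}+ds^2+|dy'|^2+|dx|^2 .
\end{equation}
Here $\eta_1$ is linear in $x$ and has no $dx$ components. With $f$ and $f'$ evaluated at $R_0$,
\begin{equation}\label{eta1}
\partial_{x_1}\eta_1=\sqrt f\,\Big(-\frac{f'}f\,d\hat t^{\,2}+\frac2{R_0}\big(ds^2+|dy'|^2\big)\Big).
\end{equation}

Introduce the boosted coordinates
\[
\tau=\hat t\cosh\sigma-s\sinh\sigma,\qquad y_1=s\cosh\sigma-\hat t\sinh\sigma,\qquad y=(y_1,y').
\]
Their differentials are well defined on the tube, and
\begin{equation}\label{gen}
\partial_\tau=\frac{\cosh\sigma}{\sqrt f}\,(\partial_t+\Omega Z),\qquad \Omega=\frac{\sqrt f}{R_0}\tanh\sigma .
\end{equation}
The black string (a brane, if $p>1$) of thickness $\eps$ is the Ricci-flat metric
\[
g^\eps=-V^2d\tau^2+|dy|^2+(1+U)^{\frac4{m-2}}|dx|^2,\qquad r>\eps,
\]
where $U$ and $V$ are evaluated at $\rho=r/\eps$. With $T=\tau$, the Wick rotation of $g^1$ is the product metric on $\Sigma\times\RR^p$. For large $\rho$,
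\begin{equation}\label{far}
g^\eps=\eta_0+vS+O(\rho^{4-2m}),\qquad v=\frac{4\rho^{2-m}}{m-2},\qquad S=(m-2)d\tau^2+|dx|^2 .
\end{equation}

The approximate metric on $\MM_\eps$ is
\begin{equation}\label{approx}
\bar g=\begin{cases}
g^\eps+\zeta(r/\eps)(g_\lambda-\eta_0)&\eps<r\leq r_0,\\
g_\lambda+\big(1-\zeta(2r/r_0)\big)(g^\eps-\eta_0)&r_0\leq r\leq2r_0,\\
g_\lambda&\text{outside the tubes.}
\end{cases}
\end{equation}
It is smooth, invariant and, for small $\eps$, Lorentzian. In a tube, $\iota$ acts by $(\tau,y,x)\mapsto(-\tau,-y,x)$. The permutations and $O(q)$ act orthogonally on $y'$ and on $x$. The vectors of $\RR^m$ which they fix are exactly the multiples of $\partial_{x_1}$.

\subsection{\bf Linearized operator on each piece.}\label{each}
For a tensor $w$ whose components depend only on $x$, write $[w]_{k,a}$ for the $C^{k,\alpha}$ norm of the component functions $x\mapsto w(ax)$ on $\{1\leq|x|\leq2\}$. For $S^1$-invariant tensors on $\Sigma$, and for those on $\Sigma\times\RR^p$ which are also independent of $y$, define
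\[
\|w\|_{C^{k,\alpha}_\delta(\Sigma)}=\|w\|_{C^{k,\alpha}(\Sigma\cap\{\rho\leq3\})}+\sup_{a\geq2}a^{-\delta}[w]_{k,a}.
\]
The norm of a Lorentzian tensor on the string $g^1$ is that of its Wick rotation. Integrals over $\Sigma$ use the Riemannian measure divided by the period of $\theta$.

Let $A$ be one of $-\Delta$, $P$, $L$, acting on $S^1$-invariant tensors on $\Sigma$. On the end,
\begin{equation}\label{end}
A=-\Delta_x+O(\rho^{2-m})\partial^2+O(\rho^{1-m})\partial+O(\rho^{-m}),
\end{equation}
where $\Delta_x$ is the Euclidean Laplacian on components. We use two standard facts about such operators \cite{LM85, Bar86}.
\begin{itemize}
\item[(a)] For $2-m<\delta<0$, the operator $A:C^{2,\alpha}_\delta\to C^{0,\alpha}_{\delta-2}$ is Fredholm. Its range is the annihilator of the kernel of $A$ in $C^{2,\alpha}_{2-m-\delta}$.
\item[(b)] If $w$ has polynomial growth and $\Delta_xw=O(\rho^{a-2})$ on the end, with $a\notin\mathbb Z$, then $w$ is a finite sum of homogeneous harmonic functions plus $O(\rho^a)$.
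\end{itemize}
The circle plays no role in (a), since an interior parametrix can be averaged over it. By \eqref{end} and repeated use of (b), a solution of $Aw=0$ which decays like a negative power of $\rho$ is $O(\rho^{2-m})$.

Since $\Sigma$ is Ricci-flat, decaying harmonic functions and $1$-forms vanish by the maximum principle. Thus $\Delta$ and $P$ are invertible for $2-m<\delta<0$. From \eqref{schw},
\[
\Delta u=V^{-1}(1+U)^{-\frac{2m}{m-2}}\,\partial_j\big((1-U^2)\partial_ju\big),
\]
so $\Delta(\zeta(\rho)x_j)=O(\rho^{-m})$. Taking $\delta=\frac52-m$, we obtain the harmonic functions $u_j=x_j+O(\rho^{5/2-m})$ of Proposition \ref{p2}. Computing the Christoffel symbols from \eqref{far} gives
\begin{equation}\label{K}
K:=\nabla^2u_1=\tfrac12(\partial_{x_1}v)\,S-\tfrac12(dv\otimes dx_1+dx_1\otimes dv)+O(\rho^{\frac12-m}).
\end{equation}
In particular $K\neq0$ and $K=O(\rho^{1-m})$. It has no $d\theta\,dx$ components, so it is real in both signatures. Choose a smooth function $\chi(\rho)$, with compact support in $\{\rho>2\}$, such that
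\[
\widehat K=\chi K\quad\text{satisfies}\quad\int_\Sigma\langle\widehat K,K\rangle=1 .
\]
Write $L_0=-\nabla^a\nabla_a-2\mathring R$ and $P_0=-\nabla^a\nabla_a$ for the operators of $g^1$.

\begin{prop}\label{p3}
Let $2-m<\delta<0$. On real invariant tensors, $P_0:C^{2,\alpha}_\delta(\Sigma)\to C^{0,\alpha}_{\delta-2}(\Sigma)$ is invertible, and so is
\[
\Big\{h\in C^{2,\alpha}_\delta(\Sigma):\int_\Sigma\langle h,\widehat K\rangle=0\Big\}\times\RR\longrightarrow C^{0,\alpha}_{\delta-2}(\Sigma),\qquad(h,c)\mapsto L_0h-2c\widehat K .
\]
\end{prop}
\begin{proof}
After Wick rotation, decompose tensors on $\Sigma\times\RR^p$ according to their $dy$ factors. Then $P_0$ is a direct sum of copies of $P$ and $-\Delta$ on $\Sigma$, so it is invertible. Likewise $L_0$ is the direct sum of $L$ and of copies of $P$ and $-\Delta$.

By Proposition \ref{p2}, the kernel of $L_0$ lies in the span of the $\nabla^2u_j$. Conversely $\ric'(\nabla^2u_j)=0$ by diffeomorphism invariance, and $\BB\nabla^2u_j=-\frac12P\,du_j=0$. So each $\nabla^2u_j$ is in the kernel.

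The invariant part of the kernel is spanned by $K$. By (a) and averaging, an invariant tensor is the image of an invariant tensor if and only if it is orthogonal to $K$. The statement follows from $\int\langle\widehat K,K\rangle=1$.
\end{proof}

Let $M^*$ be $M$ with the submanifolds $S^1\times\Gamma(R_i)$ removed, and let $M_0$ be $M$ with the tubes $\{r<r_0\}$ removed. For invariant tensors set
\[
\|w\|_{C^{k,\alpha}_\delta(M^*)}=\max_{\rm tubes}\,\sup_{a\leq r_0}a^{-\delta}[w]_{k,a}+\big\|(1+R^2)^{\frac{D-2}2}w^\natural\big\|_{C^{k,\alpha}(M_0)},
\]
where the Wick rotation is taken in $t$.

\begin{prop}\label{p4}
Let $2-m<\delta<0$. On real invariant tensors, $L_{g_\lambda}$ and $P_{g_\lambda}$ are invertible from $C^{2,\alpha}_\delta(M^*)$ to $C^{0,\alpha}_{\delta-2}(M^*)$.
\end{prop}
\begin{proof}
Let $A$ be either operator. We first check that $A$ is invertible on invariant tensors on all of $M$. By Proposition \ref{p1} and self-adjointness, it suffices to show that $S^D$ has no nonzero invariant Killing field. A Killing field of $S^D\subset\CC\times\CC^p\times\RR^q$ which commutes with $T^{1+p}$ is the sum of a generator of $T^{1+p}$ and an element of $\mathfrak{so}(q)$. Invariance under $\iota$ removes the first summand, and invariance under $O(q)$ removes the second.

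In a tube, $A$ is an elliptic system in $x$ with smooth coefficients, of the form
\[
-\Delta_x+O(r)\partial^2+O(1)\partial+O(1).
\]
Suppose $Aw=0$ with $w\in C^{2,\alpha}_\delta(M^*)$. Since $\delta>2-m$, the boundary terms on small spheres about $x=0$ tend to zero. So $w$ is a distributional solution across $x=0$. It is therefore smooth on $M$, and hence zero.

For surjectivity, recall that the Newton potential inverts $\Delta_x$ between the spaces with weights $r^\delta$ and $r^{\delta-2}$ on $\RR^m\setminus\{0\}$. If we cut off $A+\Delta_x$ outside a small ball, it has small norm between these spaces. A Neumann series then solves $Aw_0=e$ near $x=0$ in each tube, for any given $e\in C^{0,\alpha}_{\delta-2}(M^*)$. Cut off $w_0$. The remainder $e-Aw_0$ vanishes near the tori, and we remove it with the inverse on $M$. Each step is bounded uniformly in the parameters.
\end{proof}

\subsection{\bf Nondegeneracy of the background.}\label{ex1}
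\begin{proof}[Proof of Proposition \ref{p1}]
Since $M$ has constant curvature $\lambda$, we have $L=\nabla^*\nabla+2\lambda$ on trace-free tensors and $L=\nabla^*\nabla-2\lambda(D-1)$ on multiples of the metric. Also $P=\nabla^*\nabla-\lambda(D-1)$.

Let $\lambda=1$. The eigenvalues of $-\Delta$ on functions are $0,D,2D+2,\dots$, and $2D-2$ is not among them. So $L$ is injective, and hence invertible. The operator $P$ is the Hodge Laplacian minus $2D-2$, so it has no exact forms in its kernel. For coclosed $\xi$ we have $\int\langle P\xi,\xi\rangle=2\int|\DD\xi|^2$. Thus the kernel of $P$ consists of Killing forms.

Let $\lambda=-1$. Each of the three operators is $A=\nabla^*\nabla+c$ with $c\geq-2$. For $a>0$, a direct computation gives
\[
-\Delta f^{-a/2}\geq a(D-1-a)f^{-a/2}.
\]
At an interior positive maximum of $f^{a/2}|w|$, Kato's inequality therefore yields
\begin{equation}\label{maxp}
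\big(a(D-1-a)-2\big)|w|\leq|Aw|.
\end{equation}
Since $D\geq5$, the constant on the left is positive for $a=D-2$ and for $a=D-\frac52$.

Taking $a=D-\frac52$ shows that $A$ is injective on tensors which are $O(f^{(2-D)/2})$. Taking $a=D-2$ shows that the Dirichlet problems on the domains $\{R\leq j\}$ are uniquely solvable, with $\sup f^{a/2}|w|\leq C\sup f^{a/2}|Aw|$. Letting $j\to\infty$ and using Schauder estimates gives surjectivity.
\end{proof}

\subsection{\bf The kernel on the Schwarzschild manifold.}\label{ex2}
\begin{proof}[Proof of Proposition \ref{p2}]
We may assume that $h$ is real. As noted in Section \ref{each}, $h=O(\rho^{2-m})$. Its trace and divergence are harmonic and decay, so they vanish. Hence $\BB h=0$ and $\ric'(h)=0$. The parts of $h$ which are odd and even under $\theta\mapsto-\theta$ have the same properties.

Put $\nu=m-2$ and $\ell=\log\rho$, and let $g_S$ be the round metric on $S^{m-1}$. Then $g_\Sigma=V^2d\theta^2+g_0$, where
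\[
V=\tanh(\nu\ell/2),\qquad g_0=\big(2\cosh(\nu\ell/2)\big)^{4/\nu}(d\ell^2+g_S).
\]
Smooth $S^1$-invariant symmetric tensors on $\Sigma$ are built from $|dz|^2$, $V\,dV$, $V^2d\theta$ and tensors on $S^{m-1}$, with coefficients which are smooth and even in $\ell$. Steps 1--3 show that $h=\mathcal L_Wg_\Sigma$ for a smooth $S^1$-invariant vector field $W$ with $|W|\leq C\rho(1+\log\rho)$. Step 4 identifies $W$.

\emph{Step 1: the odd part.} This part is $V^2(d\theta\otimes a+a\otimes d\theta)$, where $a$ is a smooth $1$-form on $\{\ell\geq0\}$ which extends invariantly under $\ell\mapsto-\ell$. The linearized equation is $\dv_{g_0}(V^3da)=0$. Pair it with $a$ and integrate. The boundary term vanishes at $V=0$ and is $O(\rho^{2-m})$ at infinity. So $da=0$. Since $m\geq3$, we have $a=d\psi$ for a function $\psi$, and $W=\psi\,\partial_\theta$ has the required properties.

\emph{Step 2: a scalar equation for the even part.} The even part is a solution $(\dot g_0,\dot V)$ of the linearization of the static equations $V\ric_{g_0}=\nabla^2V$, $\Delta V=0$. Following \cite{AM17}, use the variables
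\[
\tilde g=\Big(\frac{1-V^2}4\Big)^{2/\nu}g_0,\qquad\Phi=\log\frac{1+V}{1-V}.
\]
By the formula for a conformal change, the static equations become
\begin{equation}\label{cyl}
\ric_{\tilde g}-\coth\Phi\,\nabla^2\Phi+\tfrac1\nu\,d\Phi^2=\tfrac1\nu|\nabla\Phi|^2\tilde g,\qquad\Delta\Phi=0,
\end{equation}
where all operators refer to $\tilde g$. The Bochner formula then gives
\begin{equation}\label{boch}
\Delta|\nabla\Phi|^2-\coth\Phi\,\langle\nabla|\nabla\Phi|^2,\nabla\Phi\rangle=2|\nabla^2\Phi|^2 .
\end{equation}
For Schwarzschild, $\tilde g=d\ell^2+g_S$ and $\Phi=\nu\ell$, so $\nabla^2\Phi=0$. Since $1-V^2$ is comparable to $\rho^{2-m}$, the variations of $\tilde g$ and $\Phi$ are bounded on the cylinder, together with their derivatives.

Let $Q$ be the variation of $|\nabla\Phi|^2$. At $\ell=0$ it is a multiple of $h(e_\theta,e_\theta)-h(e_V,e_V)$, where $e_\theta$ and $e_V$ are the unit polar vectors of the $z$-plane. This difference vanishes at $z=0$ by rotation invariance. By the linearization of \eqref{boch}, the coefficient $b(\ell)$ of a spherical harmonic in $Q$, with eigenvalue $\mu\geq0$, satisfies
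\[
b''-\nu\coth(\nu\ell)\,b'=\mu b,\qquad b(0)=b'(0)=0 .
\]
The function $bb'/\sinh\nu\ell$ tends to zero at $\ell=0$, and its derivative is $(b'^2+\mu b^2)/\sinh\nu\ell\geq0$. If it were positive somewhere, $b^2$ would grow exponentially. Hence $b=0$, and $Q=0$.

\emph{Step 3: the even part is a Lie derivative.} Let $W=\nu^{-1}\dot\Phi\,\partial_\ell+W^T$. Here $W^T$ is tangent to the spheres and vanishes at $\ell=0$. It is determined by integration in $\ell$ so that $\mathcal L_W\tilde g$ and the variation of $\tilde g$ have the same mixed components. The function $\dot\Phi$ is odd in $\ell$ and $W^T$ is even, so $W$ is smooth on $\Sigma$. On the cylinder, $W$ and its derivatives are bounded by $C(1+\ell)$.

Subtract $\mathcal L_W(\tilde g,\Phi)$ from the variation. Then $\dot\Phi=0$, and $Q=0$ says that the $d\ell^2$ component vanishes too. What remains is a family $k(\ell)$ of tensors on $S^{m-1}$, even in $\ell$ and of at most linear growth. The second equation of \eqref{cyl}, and the mixed and tangential parts of the first, give
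\begin{equation}\label{keq}
\tr k'=0,\qquad\dv k'=0,\qquad k''+\nu\coth(\nu\ell)\,k'=2\big(\ric'_{g_S}(k)-\nu k\big).
\end{equation}

Decompose $k=k_{TT}+\mathcal L_Yg_S+\psi g_S$, with $k_{TT}$ transverse and trace-free. The operator on the right of \eqref{keq} equals $\nabla^*\nabla+2$ on transverse trace-free tensors. It preserves their orthogonal complement and annihilates Lie derivatives. By the first two equations, $k-k_{TT}$ is independent of $\ell$. The trace of the third equation then gives $\Delta\psi=-(m-1)\psi$. Thus $\psi g_S=-\nabla^2\psi$, and $k-k_{TT}$ is the Lie derivative of $g_S$ along a fixed vector field. We add this field to $W$.

The coefficient $b(\ell)$ of an eigentensor in $k_{TT}$ satisfies
\[
b'(\ell)\sinh\nu\ell=\mu\int_0^\ell b(a)\sinh\nu a\,da,\qquad\mu\geq2 .
\]
If $b(0)=0$, this forces $b=0$. If $b(0)>0$, then $b$ is increasing and $b'(\ell)\geq c\,b(\ell-1)$ for $\ell\geq2$, with $c>0$. Then $b$ grows exponentially, which is impossible. The case $b(0)<0$ is the same. So $k_{TT}=0$.

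\emph{Step 4: the vector field.} We now have $h=\mathcal L_Wg_\Sigma$. Since $\BB h=0$, the field $W$ is harmonic. Interior estimates give $W=O(\rho^{5/4})$, so $\Delta_xW=O(\rho^{-7/4})$ by \eqref{end}. By (b), $W$ is linear in $x$ up to $O(\rho^{1/4})$. As $h$ decays, the linear part is a rotation of $\RR^m$. This is a Killing field of $\Sigma$, and we subtract it.

Now $\Delta_xW=O(\rho^{-11/4})$, so $W$ is constant up to $O(\rho^{-3/4})$. After subtracting a combination of $\partial_\theta$ and the $\nabla u_j$, we are left with a decaying harmonic field, which is zero. Hence $h$ is a combination of the $\nabla^2u_j$.
\end{proof}

\section{Proof of the main theorems}\label{main}
From now on $\delta=-\frac14$, which lies in $(2-m,0)$ for every $m\geq3$. We look for $g=\bar g+h$, with $h$ real and invariant, as a zero of the gauged operator
\begin{equation}\label{N}
\mathbf N[h]=E(\bar g+h)-\DD_{\bar g+h}\BB_{\bar g}h .
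\end{equation}
By \eqref{ids}, its linearization at $h=0$ is $\frac12L_{\bar g}$.

\subsection{\bf Weighted spaces on $\MM_\eps$.}
In a tube, let $w_\eps$ be the tensor on the string $g^1$ with components $w(\eps x)$. Define
\begin{align*}
\|w\|_{C^{k,\alpha}_\delta}={}&\max_{\rm tubes}\Big(\eps^{-\delta}\|w_\eps^\natural\|_{C^{k,\alpha}(\Sigma\cap\{\rho\leq3\})}+\sup_{2\eps\leq a\leq r_0}a^{-\delta}[w]_{k,a}\Big)\\
&+\big\|(1+R^2)^{\frac{D-2}2}w^\natural\big\|_{C^{k,\alpha}(M_0)},
\end{align*}
and similarly for other weights. In the first term the Wick rotation is taken in the coordinate $\tau$ of that tube. In the last term it is taken in $t$. Thus each horizon has its own regularity condition, and no relation between the surface gravities is imposed. We write $C^{k,\alpha}_\delta$ for the space of real invariant tensors of finite norm.

\begin{lemma}\label{error}
$\|E(\bar g)\|_{C^{0,\alpha}_{\delta-2}}\leq C\eps$.
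\end{lemma}
\begin{proof}
Outside the tubes $E(\bar g)=0$. Since $\delta<0$, it is enough to show that $r^2E(\bar g)=O(\eps)$ in the tubes. For $r\leq3\eps$ this holds because $g^\eps$ is Ricci-flat, and $\bar g-g^\eps$ is $O(\eps)$ and supported in $r\geq2\eps$. For $r\geq r_0$ it holds because $\bar g-g_\lambda=O(\eps^{m-2})$.

In between, $\bar g=\eta_0+A_1+A_2$, with $A_1=g^\eps-\eta_0=O((\eps/r)^{m-2})$ and $A_2=g_\lambda-\eta_0=O(r)$. Since $\eta_0$ is flat, Taylor's formula gives
\[
\ric_{\bar g}-\ric_{g^\eps}-\ric_{g_\lambda}=O\big(r^{-1}(\eps/r)^{m-2}\big).
\]
The left side equals $E(\bar g)+(D-1)\lambda A_1$. Hence $r^2E(\bar g)=O(r(\eps/r)^{m-2})$, which is $O(\eps)$.
\end{proof}

\subsection{\bf Analysis of the linearized operator.}
Let $\widehat K_i$ be the tensor supported in the $i$-th tube with components $\eps^{-2}\widehat K(x/\eps)$. Let $\mathcal H\subset C^{2,\alpha}_\delta$ be the space of symmetric tensors with $\int_\Sigma\langle h_\eps,\widehat K\rangle=0$ in every tube. Give $\mathcal H\times\RR^N$ the norm $\|h\|_{C^{2,\alpha}_\delta}+\eps^{-\delta}|c|$.

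\begin{theorem}\label{Thm3}
For small $\eps$, the operators
\[
\mathbf L:\mathcal H\times\RR^N\to C^{0,\alpha}_{\delta-2},\qquad\mathbf L(h,c)=L_{\bar g}h-2\sum_ic_i\widehat K_i,
\]
and $P_{\bar g}:C^{2,\alpha}_\delta\to C^{0,\alpha}_{\delta-2}$ are invertible. Their inverses are bounded independently of $\eps$.
\end{theorem}
\begin{proof}
We use logarithmic cut-off functions as in \cite{DK90, Lin13}. In the tubes let $\vartheta=5\log(r/\eps)/|\log\eps|$, and set
\[
\gamma_2=\zeta(\vartheta),\qquad\gamma_1=1-\gamma_2,\qquad\beta_1=1-\zeta(\vartheta-1),\qquad\beta_2=\zeta(\vartheta+1).
\]
Extend these functions by constants outside the tubes. Then $\beta_j\gamma_j=\gamma_j$. Each of the four functions has derivatives of order $j\geq1$ bounded by $C_jr^{-j}/|\log\eps|$. So its commutator with $L_{\bar g}$ has norm at most $C/|\log\eps|$ from $C^{2,\alpha}_\delta$ to $C^{0,\alpha}_{\delta-2}$.

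On the support of $\beta_1$ we have $r\leq\eps^{1/5}$ and $\bar g-g^\eps=O(r)$. There $L_{\bar g}$ differs from the rescaling of $L_0$ by an operator of norm at most $C\eps^{1/5}$. This bound includes the term containing $\lambda$. On the support of $\beta_2$ we have $r\geq\eps^{4/5}$ and $\bar g-g_\lambda=O((\eps/r)^{m-2})$. There $L_{\bar g}-L_{g_\lambda}$ has norm at most $C\eps^{1/5}$.

Let $e\in C^{0,\alpha}_{\delta-2}$. In the $i$-th tube, let $(h_i,c_i)$ solve the rescaled problem of Proposition \ref{p3} with right side $\gamma_1e$. Rescaling multiplies the norms of the data and of the solution by the same factor $\eps^{-\delta}$. So the bound for this solution is independent of $\eps$. Define
\[
He=\Big(\sum_i\beta_1h_i+\beta_2L_{g_\lambda}^{-1}(\gamma_2e),\ (c_1,\dots,c_N)\Big).
\]
On the support of $\widehat K_i$ we have $\beta_1=1$ and $\beta_2=0$. Hence $He\in\mathcal H\times\RR^N$. By Propositions \ref{p3} and \ref{p4}, $\|H\|\leq C$. The estimates above give $\|\mathbf LH-1\|\leq C/|\log\eps|$, so $\mathbf L$ is surjective.

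Conversely, let $(h,c)\in\mathcal H\times\RR^N$. Apply Proposition \ref{p3} to $(\gamma_1h,c_i)$ in each tube, and Proposition \ref{p4} to $\gamma_2h$. The same estimates give
\[
\|(h,c)\|\leq C\|\mathbf L(h,c)\|+C|\log\eps|^{-1}\|h\|.
\]
For small $\eps$ the last term can be absorbed. This proves injectivity and the uniform bound. The proof for $P_{\bar g}$ is the same, without the constants $c_i$.
\end{proof}

\subsection{\bf The nonlinear equation and its obstruction.}
Write $\mathbf N[h]=E(\bar g)+\frac12L_{\bar g}h+\mathbf q[h]$. Consider any of the rescaled charts used to define the norms. In it, $\bar g$ (or $\bar g^\natural$), its inverse and their derivatives are uniformly bounded, and $\mathbf N$ is a smooth function of the $2$-jet of $h$. The $C^{2,\alpha}$ norm of $h$ in such a chart is at most $C\eps^\delta\|h\|_{C^{2,\alpha}_\delta}$. As long as this quantity is small for $h$ and $h'$, it follows that
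\begin{equation}\label{quad}
\|\mathbf q[h]-\mathbf q[h']\|_{C^{0,\alpha}_{\delta-2}}\leq C\eps^\delta\big(\|h\|_{C^{2,\alpha}_\delta}+\|h'\|_{C^{2,\alpha}_\delta}\big)\|h-h'\|_{C^{2,\alpha}_\delta}.
\end{equation}

\begin{lemma}\label{fix}
For small $\eps$ there is a unique $(h,c)\in\mathcal H\times\RR^N$ with $\|h\|_{C^{2,\alpha}_\delta}\leq\eps^{1/2}$ and
\begin{equation}\label{mod}
\mathbf N[h]=\sum_ic_i\widehat K_i .
\end{equation}
It satisfies $\|h\|_{C^{2,\alpha}_\delta}\leq C\eps$. For fixed $\eps$, the vector $c$ depends continuously on the parameters $(R_i,\sigma_i)$.
\end{lemma}
\begin{proof}
Equation \eqref{mod} says that $(h,c)=-2\mathbf L^{-1}(E(\bar g)+\mathbf q[h])$. Consider the first component of the right side as a map of $h$. By Theorem \ref{Thm3} and \eqref{quad}, it has Lipschitz constant at most $C\eps^{1/4}$ on the ball of radius $\eps^{1/2}$. By Lemma \ref{error}, its value at $0$ has norm at most $C\eps$. So it is a contraction of this ball, and its fixed point has norm at most $C\eps$.

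Now take a convergent sequence of parameters, with $\eps$ fixed. The charts which define the norms vary continuously with the parameters. By the Arzel\`a--Ascoli theorem, any subsequence of the solutions has a further subsequence along which $c$ converges and $h$ converges locally in $C^2$ in these charts. The limit solves \eqref{mod} for the limiting parameters. It lies in $\mathcal H\times\RR^N$ and has $\|h\|\leq C\eps$. Continuity follows from uniqueness.
\end{proof}

\begin{lemma}\label{obs}
With $\mathcal F$ as in \eqref{F}, and uniformly in the parameters,
\[
c_i=\frac{2|S^{m-1}|}{R_i\sqrt{f(R_i)}}\,\mathcal F(R_i,\sigma_i)\,\eps+O(\eps^{11/8}).
\]
\end{lemma}
\begin{proof}
Rescale the $i$-th tube by $\eps$, and write $h$ for $h_\eps$. By Lemma \ref{fix}, $h=O(\eps^{3/4}\rho^{-1/4})$ with two derivatives. By \eqref{taylor} and \eqref{approx},
\[
\bar g_\eps=g^1+\eps k+O(\eps^2\rho^2),\qquad k=\zeta(\rho)\eta_1 .
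\]
Let $\rho_1=\eps^{-1/2}$. On $\{\rho\leq3\rho_1\}$, equation \eqref{mod} multiplied by $\eps^2$ reads
\begin{equation}\label{inner}
c_i\widehat K=\eps\ric'_{g^1}(k)+\tfrac12L_0h+e,\qquad|e|\leq C\big(\eps^2+\eps^{7/4}\rho^{-5/4}+\eps^{3/2}\rho^{-5/2}\big).
\end{equation}
The three terms in the bound come from the rest of $E(\bar g)$, from the difference between the rescaled $L_{\bar g}$ and $L_0$, and from $\mathbf q[h]$, in this order.

Pair \eqref{inner} with $\psi K$, where $\psi=1-\zeta(\rho/\rho_1)$, and integrate over $\Sigma$. After Wick rotation every tensor involved extends across $\rho=1$, so no boundary term arises there. The left side gives $c_i$. Since $K=O(\rho^{1-m})$, the term $e$ contributes at most
\[
C(\eps^2\rho_1+\eps^{7/4}+\eps^{3/2})\leq C\eps^{3/2}.
\]
Since $L_0K=0$,
\[
\Big|\int\langle L_0h,\psi K\rangle\Big|=\Big|\int\langle h,[L_0,\psi]K\rangle\Big|\leq C\eps^{3/4}\rho_1^{-5/4}=C\eps^{11/8}.
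\]
For $\rho\geq3$ the tensor $k$ is linear in $x$, so $\ric'_{\eta_0}(k)=0$ there. Hence $\ric'_{g^1}(k)=O(\rho^{1-m})$, and removing $\psi$ from the remaining term changes it by $O(\eps\rho_1^{2-m})$. We conclude that
\begin{equation}\label{cI}
c_i=\eps I+O(\eps^{11/8}),\qquad I=\int_\Sigma\langle\ric'_{g^1}(k),K\rangle .
\end{equation}

To compute $I$, use $\ric'(k)=\frac12L_0k+\DD\BB k$, together with $L_0K=0$ and $\dv K=0$. Integration by parts gives
\[
I=\lim_{a\to\infty}\int_{\rho=a}\Big(\tfrac12\langle k,\partial_\rho K\rangle-\tfrac12\langle\partial_\rho k,K\rangle+K(\BB k,\partial_\rho)\Big).
\]
In the limit we may use the metric $\eta_0$ and the leading part of \eqref{K}, which is homogeneous of degree $1-m$. Since $\eta_1$ has no $dx$ components, to leading order
\[
\langle k,K\rangle=\tfrac12(\partial_{x_1}v)\langle S,\eta_1\rangle,\qquad\BB k=-\tfrac12d\tr\eta_1,\qquad K(\,\cdot\,,\partial_\rho)=-\tfrac12(\partial_\rho v)\,dx_1 .
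\]
Also
\[
\int_{\rho=a}\partial_\rho v=-4|S^{m-1}|,\qquad\int_{\rho=a}\frac{x_j}\rho\,\partial_{x_1}v=-\frac4m|S^{m-1}|\,\delta_{1j}.
\]
By homogeneity, the first two terms of the integrand add up to $-\frac m{2\rho}\langle k,K\rangle$. They contribute $|S^{m-1}|\langle S,\partial_{x_1}\eta_1\rangle$. The third term contributes $-|S^{m-1}|\tr\partial_{x_1}\eta_1$. Thus
\[
I=|S^{m-1}|\,\langle S-\eta_0,\partial_{x_1}\eta_1\rangle,\qquad S-\eta_0=(m-1)d\tau^2-|dy|^2 .
\]

Put $b=(m-2)\sinh^2\sigma_i$. The $d\hat t^{\,2}$ component of $S-\eta_0$ is $b+m-1$, and its trace over the directions $s,y'$ is $b-p$. By \eqref{eta1}, with $R=R_i$,
\begin{align*}
\langle S-\eta_0,\partial_{x_1}\eta_1\rangle&=\frac2{R\sqrt f}\Big(\lambda R^2(b+m-1)+(1-\lambda R^2)(b-p)\Big)\\
&=\frac2{R\sqrt f}\Big(b-p+\lambda(D-2)R^2\Big).
\end{align*}
Since $m-2=D-3-p$, the last bracket is $\mathcal F(R_i,\sigma_i)$. Together with \eqref{cI}, this proves the lemma.
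\end{proof}

\subsection{\bf Proof of Theorems \ref{Thm1} and \ref{Thm2}.}
\emph{Choice of the parameters.} In Theorem \ref{Thm1} we have $p-\lambda(D-2)R_i^2>0$. So $\mathcal F(R_i,\cdot)$ has a simple zero $\sigma_i^0>0$. Consider the cube $|\sigma_i-\sigma_i^0|\leq\eps^{1/4}$. By Lemma \ref{obs}, for small $\eps$ the function $c_i$ has opposite signs on the two faces $\sigma_i=\sigma_i^0\pm\eps^{1/4}$. Since $c$ is continuous, the Poincar\'e--Miranda theorem gives a point of the cube where $c=0$.

In Theorem \ref{Thm2} we keep $\sigma_1=0$ and vary the radius. The function $\mathcal F(\cdot,0)$ has a simple zero at $R_*=\sqrt{p/(D-2)}$. So $c_1=0$ for some $R_1$ with $|R_1-R_*|\leq\eps^{1/4}$.

In both cases we obtain a real invariant tensor $g=\bar g+h$ with $\mathbf N[h]=0$ and $\|h\|_{C^{2,\alpha}_\delta}\leq C\eps$. In the static orthonormal frames of the two models, $g$ is uniformly close to $g^\eps$ on $\{r\leq\sqrt\eps\}$ and to $g_\lambda$ elsewhere. In particular it is Lorentzian.

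\emph{The Einstein equation.} In each chart, $\mathbf N[h]=0$ is a quasilinear system for $h$ or $h^\natural$. Its principal symbol is a small perturbation of a scalar elliptic symbol, so $h$ is smooth. Let $\xi=\BB_{\bar g}h$. Applying $\BB_g$ to \eqref{N} and using \eqref{ids}, we find $P_g\xi=0$. By Schauder estimates, $\xi\in C^{2,\alpha}_\delta$; no bound uniform in $\eps$ is needed here.

The operator $P_g-P_{\bar g}$ has norm at most $C\eps^\delta\|h\|\leq C\eps^{3/4}$. By Theorem \ref{Thm3}, $P_g$ is injective. Hence $\xi=0$ and $E(g)=0$. Property (i) follows from the bound on $h$. In Theorem \ref{Thm2} the metric is invariant under $t\mapsto-t$, so it is static.

\emph{The horizons.} For $r<2\eps$ we have $\bar g=g^\eps$. There $h^\natural$ solves an analytic elliptic system on an open subset of $\Sigma$ containing $\{z=0\}$. Smooth solutions of such systems are real-analytic \cite{Mor58}. So Lemma \ref{horizon} applies, with $T=\tau$, surface gravity $\kappa/\eps$ and $Y=\RR^p\times S^{m-1}$.

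The identifications $\varphi_a\sim\varphi_a+2\pi$ act on the extension by boosts of $(z_+,z_-)$ combined with translations of $y$. These translations form a lattice, because the plane $\hat t=0$ projects isomorphically onto the $y$-space. Hence the action is free and proper, and the bifurcation surface of the quotient is $T^p\times S^{m-1}$. The generator is given by \eqref{gen}, and $\mathcal F(R_i,\sigma_i^0)=0$ gives \eqref{omega}. This proves (ii).

If $\lambda=1$, the same argument applies near $R=1$, with $T=t$, $V=\sqrt f$ and $Y=S^{D-2}$. If $\lambda=-1$, then $h^\natural$ and its first two covariant derivatives are bounded by $CR^{2-D}$ in the hyperbolic metric. Since $D-2\geq3$, the tensor $R^{-2}h$ extends by zero to a $C^2$ tensor on the compactification with defining function $1/R$. This proves (iii).

\emph{Causal structure.} In the coframe $(Vd\tau,dy_1)$, the form $d\hat t$ has components $(V^{-1}\cosh\sigma,\sinh\sigma)$. So it is uniformly timelike for $g^\eps$. It is also uniformly timelike for $g_\lambda$. Hence $dt$ is timelike for $g$.

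On $\{r\leq\sqrt\eps\}$, the fields $\pm\partial_\tau+aV\partial_r$ are timelike for a small constant $a>0$. Their integral curves lead from any point of this region to $r=\sqrt\eps$. On the rest of $\MM_\eps$, which is connected, $\partial_t$ is timelike. There any spatial path, traversed slowly enough, lifts to a future directed and to a past directed timelike curve. Therefore $\MM_\eps\subset I^+(\mathcal O)\cap I^-(\mathcal O)$.

Every point added in the extension has $z_-\leq0$ or $z_+\leq0$. A future directed timelike curve crosses the null hypersurface $z_-=0$ only with $z_-$ decreasing. So points with $z_-\leq0$ are not in $I^-(\mathcal O)$. Similarly, points with $z_+\leq0$ are not in $I^+(\mathcal O)$. This proves (iv). \qed

\begin{proof}[Proof of Corollary \ref{Cor1}]
Apply Theorem \ref{Thm2} with $p=1$ and $D=n+1$, and write $g=-u^2dt^2+\gamma$. For such a metric, \eqref{ein} is the system in the statement. The slice $t=0$ continues through each bifurcation surface as $\{z_+=z_-\}$. Under $z_\pm\mapsto-z_\pm$ the metric $\gamma$ is even, and $u$ extends to a smooth odd function. Hence $\gamma$ and $u$ extend smoothly to the double of the closed slice, and $u$ vanishes exactly on the two bifurcation surfaces.

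The slice is a ball with a neighborhood of an unknotted circle removed. This is $B^2\times S^{n-2}$ with a ball removed, and its double is $(S^2\times S^{n-2})\#(S^1\times S^{n-1})$.
\end{proof}

\noindent\textbf{Remark 3.}
If $\lambda=1$ and $R^2>p/(D-2)$, then $\mathcal F(R,\sigma)>0$ for every $\sigma$. By Lemma \ref{obs}, the construction then gives no solution. All the horizons obtained here are thin and nondegenerate. We do not address their stability, nor the thick anti-de Sitter rings found numerically in \cite{FT15}.

\end{document}
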